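\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{es}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trg}{dim.trg}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\pD}{{}^pD}
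\newcommand{\pH}{{}^pH}
\newcommand{\pt}{{}^p\tau}
\newcommand{\ULA}{D^{\mathrm{ULA}}}
\newcommand{\et}{\text{\'et}}

\title{Perversity and local acyclicity in non-Archimedean geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a perverse t-structure on the universally locally acyclic étale complexes of Fargues and Scholze. It exists over any base, on a class of v-stacks which contains rigid spaces, compactifiable perfectoid spaces of finite dimension, Banach--Colmez spaces and their quotients by linear $p$-adic Lie groups. No stratification is chosen and stalks may be infinite dimensional. The t-structure is self-dual, is compatible with base change and smooth pullback, and makes the nearby cycles functor of every formal model exact. We deduce Artin vanishing for these complexes.
\end{abstract}

\maketitle
\tableofcontents

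\section{Introduction}

Perverse sheaves were introduced at the start of the 1980's in \cite{BBD}. On an algebraic variety, they are defined by bounding the dimensions of the supports of a constructible complex and of its dual. Much of their usefulness comes from Artin vanishing and from the exactness of nearby cycles.

The étale cohomology of non-Archimedean spaces, built by Berkovich, Huber \cite{Hub} and Scholze \cite{ECD}, has no theory of the same scope. Bhatt and Hansen \cite{BH} developed one for Zariski-constructible sheaves on rigid spaces in characteristic zero, and Artin vanishing for such sheaves is the subject of \cite{Han}, \cite{BM} and \cite{GZ}. The sheaves of the local Langlands programme are of another kind. They live on diamonds, their stalks are infinite dimensional, and they jump along subsets which are not Zariski closed. Fargues and Scholze point out in \cite[\S I.6]{FS} that a general theory of perverse sheaves is missing from $p$-adic geometry, even on the $B_{\mathrm{dR}}^+$-Grassmannian, because a point of an adic space has no satisfactory dimension. Both they and Caraiani, Hamann and Zhang \cite{CHZ} work with t-structures glued along a given stratification. The purpose of this paper is to show that the finiteness condition of \cite{FS}, universal local acyclicity, suffices for an intrinsic theory.

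\subsection{Motivation}\label{motivation}

Let $X$ be a separated adic space of finite type over an algebraically closed field. As a topological space, $X$ is the limit of the special fibres of its formal models. Gaisin and Welliaveetil \cite{GW} call a complex \emph{semi-constructible} if its nearby cycles are constructible on all formal models of all quasi-compact separated étale $X$-spaces. They prove that nearby cycles commute with Verdier duality and that semi-constructible complexes are reflexive. Caraiani and Scholze \cite[\S 6.1]{CS} use perversity of nearby cycles as a substitute for perversity on $X$. These two works suggest the following.

\medskip
\noindent\emph{Question}: Is there a t-structure for which every nearby cycles functor is exact?
\medskip

For the classes of \cite{GW} the answer is no. Let $j$ be the inclusion of a smaller closed disc in the unit disc and let $\sF=Rj_*\Lambda[1]$. On the standard model, $R\psi\sF$ is a skyscraper in degree $-1$. On the blow-up where $j$ becomes an open immersion, it is perverse. A truncation $\pH^{-1}(\sF)$ would therefore have zero nearby cycles on the blow-up, with nonzero direct image. In general, the obstruction is that direct image along an admissible blow-up is not t-exact. We show that this obstruction vanishes for universally locally acyclic (ULA) complexes.

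\subsection{The perverse t-structure}

We work with \emph{locally affinoid} diamonds. Up to finiteness conditions, these are the diamonds which étale locally become affinoid perfectoid in a pro-$p$ tower. We also allow v-stacks with suitable atlases by such diamonds (cf.\ \S\ref{stacks}).

Suppose first that the base is an algebraically closed field with value group $\mathbb{R}_{>0}$. For $x\in X$, let $e(x)$ be the transcendence degree of the residue field of the valuation $x$ over that of the base. The condition
\[
\mathcal{H}^i(\sF)_{\bar x}=0\quad\text{for all }x\in X\text{ and all }i>-e(x)
\]
defines the connective part of a t-structure on all étale complexes, for formal reasons. We prove that \emph{its truncation functors preserve ULA complexes, and that on these complexes they commute with nearby cycles and with every base change}. The result is Theorem \ref{main}. For every locally affinoid morphism $X\to S$ of small v-stacks, it provides a perverse t-structure on $\ULA(X/S)$ which is self-dual, detected on geometric fibres and compatible with smooth pullback. This is the analogue for diamonds of the theorem of Hansen and Scholze for schemes \cite[Theorem 1.9]{HS}.

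On a rigid space over $\mathbb{C}_p$ we have inclusions
\[
\{\text{Zariski-constructible}\}\subset\{\text{ULA}\}\subset\{\text{semi-constructible}\}.
\]
An example showing that the first is strict appears in \cite{ALBM}. The following table compares the three classes.

\begin{center}
\begin{tabular}{|p{4.1cm}|c|c|c|}
\hline
 & Zariski-constructible & ULA & semi-constructible\\ \hline
stable under duality & Yes & Yes & Yes\\ \hline
allows infinite stalks & No & Yes & Yes\\ \hline
defined on diamonds & No & Yes & No\\ \hline
t-structure with exact nearby cycles & Yes \cite{BH} & Yes (here) & No\\ \hline
\end{tabular}
\end{center}

\subsection{Artin vanishing}

In \S\ref{applications} we show that perversity is characterized by Artin vanishing on affinoids, together with its dual. In particular, a ULA sheaf on a $d$-dimensional affinoid has no cohomology above degree $d$, whatever its rank. We also show that the Hodge--Tate direct image of \cite{CS} is a perverse sheaf on the quotient of the flag variety by a compact open subgroup. The Schubert varieties in the $B_{\mathrm{dR}}^+$-Grassmannian are covered by Remark \ref{closed}, with no equivariance assumption on the sheaves.

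\subsection{Unique continuation}

The proof rests on the following observation. On a ray in the analytic line, the support of a section of an overconvergent sheaf is closed, while the support of a section of a Huber constructible sheaf is open. Local acyclicity produces sheaves of both kinds. After a generic Fourier transform, in the manner of Katz and Laumon \cite{KL}, they have the same nearby cycles. This gives a unique continuation principle, which removes the obstruction described above (\S\ref{continuation}). In \S\ref{truncation} we glue the truncations over all models and prove that the result is ULA. The last step uses the generic hyperplane sections of Beilinson \cite{Bei}, and the results of \cite{HS} over valuation rings.

We do not treat residue characteristic zero, $p$-torsion coefficients, or diamonds which are not locally affinoid.

\medskip
\noindent\textit{Notation:} We fix primes $\ell\neq p$ and an algebraic extension $\Lambda$ of $\mathbb{F}_\ell$. Tate twists are ignored. Adic spaces are identified with their diamonds, and $\bD^n$ is the closed unit polydisc. For a non-Archimedean field $L$, we write $\tilde L$ for the residue field and $\Spa L$ for $\Spa(L,\cO_L)$. Limits of derived categories are formed in $\infty$-categories.

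\section{Locally affinoid diamonds}

Our references are \cite{ECD} and \cite[\S IV.2]{FS}. We use the following facts from \cite{ECD} without comment. Direct image along a quasi-compact quasi-separated (qcqs) map commutes with base change on $D^+$ (Proposition 17.6). Quasi-compact separated étale maps, affinoid étale maps and cohomology are compatible with cofiltered limits (Propositions 11.23, 6.4 and 14.9). Finite $\trg$ gives a bound on cohomological dimension (Theorem 22.11).

\subsection{Universal local acyclicity}\label{ula}

Let $\pi:X\to S$ be a compactifiable map of locally spatial diamonds with locally finite $\trg$. By \cite[Definition IV.2.1, Proposition IV.2.4]{FS}, a complex $\sF$ on $X$ is ULA if and only if it has the following two properties.
\begin{enumerate}
\item[(a)] It is \emph{overconvergent}: all specialization maps between its geometric stalks are isomorphisms.
\item[(b)] Let $S'\to S$ be locally spatial and let $W\to X_{S'}$ be separated and étale, with $\pi_W:W\to S'$ quasi-compact. Then $R\pi_{W!}\sF$ is constructible.
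\end{enumerate}
On a diamond, \emph{constructible} means locally bounded with constructible cohomology sheaves in the sense of \cite[\S 20]{ECD}. This condition is v-local, and on a rigid space it is that of Huber.

We write $\ULA(X/S)$ for the locally bounded ULA complexes. Membership is v-local on $S$ and smooth local on $X$. The category is stable under proper direct image and under $D=R\mathcal{H}om(-,\pi^!\Lambda)$. On it, $D$ is an involution which commutes with base change.

Let $j:U'\to U$ be a quasi-compact injection whose image contains all points of rank one. Its pullback to a strictly local space is strictly local. Hence
\begin{equation}\label{oc}
\sG\simeq Rj_*j^*\sG\qquad\text{for overconvergent }\sG\in D^+(U).
\end{equation}
By base change, it follows that qcqs direct images preserve overconvergence.

\subsection{Charts}

\begin{defi}
A \emph{large field} is a complete algebraically closed field $L$ of characteristic $p$ with $|L^*|=\mathbb{R}_{>0}$. A \emph{large base} is a strictly totally disconnected perfectoid space $S$ whose connected components are of the form $\Spa(L,L^+)$ with $L$ large. For $X\to S$, we call the spaces $X_L=X\times_S\Spa L$ the \emph{generic fibres} of $X$.
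\end{defi}

Every small v-stack is covered by large bases: take its product with $\Spa L$ and cover the result. A strictly totally disconnected space over a large base is large.

A \emph{tower} over a locally spatial diamond $U$ is a cofiltered system of finite étale covers $U_i\to U$ in which these maps and all transition maps have constant degree, a power of $p$. Let $q:\varprojlim U_i\to U$ be its limit. The normalized traces make every $\sG\in D^+(U)$ a functorial direct summand of $q_*q^*\sG$.

\begin{defi}
Let $S$ be a large base. A spatial diamond $U$ over $S$ is \emph{$p$-affinoid} if it is compactifiable of finite $\trg$ and admits a tower whose limit is affinoid perfectoid. A locally spatial diamond $X$ over $S$ is \emph{locally affinoid} if it has an étale cover by $p$-affinoids. A \emph{chart} of $X$ is an affinoid perfectoid limit $V=\varprojlim U_i$ of a tower over a $p$-affinoid $U$ which is étale over $X$.
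\end{defi}

An affinoid perfectoid space which is étale over a chart descends to a finite level, so it is again a chart. In particular, a diamond étale over a locally affinoid one is locally affinoid.

\begin{lem}\label{stable}
\begin{enumerate}
\item Both $p$-affinoids and locally affinoid diamonds are stable under fibre products.
\item Let $X'\to X$ be a map of locally spatial diamonds which is the limit of a tower, or a torsor under a locally pro-$p$ group $G$. Then $X'$ is locally affinoid if and only if $X$ is.
\end{enumerate}
\end{lem}

\begin{proof}
A pro-finite étale cover of an affinoid perfectoid space is affinoid perfectoid. Given $p$-affinoids $U'\to U\leftarrow U''$ with limits of towers $V'$, $V$, $V''$, the space $(V'\times_UV)\times_V(V''\times_UV)$ is therefore affinoid perfectoid. It is the limit of a tower over $U'\times_UU''$, which proves (1).

A $G$-torsor is the limit of a tower over the étale cover $X'/K$, where $K\subset G$ is open and pro-$p$. So we may assume that $X'=\varprojlim X_i$ is the limit of a tower. Its pullback to a chart of $X$ is affinoid perfectoid, which gives one implication. Conversely, a $p$-affinoid $U'$ étale over $X'$ descends to some $U$ étale over some $X_i$. Each member of a tower over $U'$ descends to a finite level as well, so its limit is the limit of a tower over $U$. Compactifiability descends along the proper surjection $U'\to U$.
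\end{proof}

\subsection{Stacks and examples}\label{stacks}

By a \emph{smooth} map we mean a separated $\ell$-cohomologically smooth map which is representable in locally spatial diamonds. An \emph{atlas} is a smooth surjection.

\begin{defi}
A map $X\to S$ of small v-stacks is \emph{locally affinoid} if there is a v-cover $S_0\to S$ such that, for every large base $S'$ over $S_0$,
\begin{enumerate}
\item $X_{S'}$ has an atlas by a locally affinoid diamond over $S'$;
\item the fibre product over $X_{S'}$ of two locally affinoid diamonds is a locally affinoid diamond.
\end{enumerate}
The category $\ULA(X/S)$ consists of the complexes whose pullbacks to these atlases are locally bounded and ULA.
\end{defi}

\begin{es}\label{examples}
The following are locally affinoid, by Lemma \ref{stable}.
\begin{enumerate}
\item Perfectoid spaces which are compactifiable of finite $\trg$ over a perfectoid base.
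\item Rigid spaces over any non-Archimedean field of residue characteristic $p$. Indeed, an affinoid is a fibre of a map of polydiscs. Over a large base, the disc is perfectoid in characteristic $p$, and in characteristic zero it becomes so in the Kummer tower of $1+pT$.
\item Banach--Colmez spaces over $\mathbb{C}_p$. They are quotients of $\mathbb{Q}_p^a$-torsors over affine spaces by $\mathbb{Q}_p^b$ \cite{Col}.
\item The stacks $[Y/G]$, where $Y$ is a separated locally affinoid diamond and $G\subset\mathrm{GL}_n(\mathbb{Q}_p)$ is closed. An atlas is $(Y\times\mathrm{GL}_n)/K$, with $K\subset G$ open pro-$p$ and $\mathrm{GL}_n$ the analytic group over an untilt of characteristic zero. The fibre product of $U$ and $U'$ over $[Y/G]$ is $(\hat U\times_Y\hat U')/G$, where $\hat U$ and $\hat U'$ are the associated $G$-torsors.
\item The diamond $\mathrm{Gr}^{(d)}$ over $\mathbb{C}_p$ of lattices $\Xi\subset B^n$ of colength $d$, where $B=B_{\mathrm{dR}}^+$ has uniformizer $\xi$. Let $U$ be the space of $g\in M_n(B/\xi^{d+1})$ whose determinant is $\xi^d$ times a unit. It is locally affinoid by (3). The column span identifies $U$ with an open subspace of $(\Xi/\xi^{d+1}B^n)^n$ over $\mathrm{Gr}^{(d)}$. The latter is a quotient of two positive Banach--Colmez spaces, so $U$ is an atlas (\cite[Proposition II.3.5]{FS}, \cite[Proposition 23.13]{ECD}). Locally on a product of two charts, two lattices with bases $g$ and $g'$ are equal exactly where $\xi^dg^{-1}g'$ vanishes in $M_n(B/\xi^d)$. This gives the condition on fibre products.
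\end{enumerate}
\end{es}

\subsection{The naive t-structure}\label{naive}

Consider a topos with a conservative set of points and a bounded function $e\geq0$ on this set. Put
\[
\pD^{\leq0}=\{\sG\ :\ \sG_x\in D^{\leq-e(x)}\text{ for all }x\}.
\]
This is the connective part of a t-structure, by Gabber \cite{Gab}. Since $e$ is bounded, the truncations preserve bounded complexes. Restriction to a slice topos is t-exact, because both it and its left adjoint are right t-exact.

\begin{lem}\label{criterion}
A complex $\sG\in D^+$ lies in $\pD^{\geq0}$ if and only if $R\Gamma_W(U,\sG)\in D^{\geq-m}$ for every $U$ in a generating family and every closed $W\subset U$ on which $e\leq m$.
\end{lem}

\begin{proof}
Let $\Lambda_{W,U}$ be the sheaf which corepresents $\Gamma_W(U,-)$. Then $\Lambda_{W,U}[m]\in\pD^{\leq0}$. Conversely, a sheaf which vanishes wherever $e>m$ has a left resolution by sums of such sheaves, obtained from the supports of its sections.
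\end{proof}

From now on, unless stated otherwise, $S$ is a large base with pseudo-uniformizer $\varpi$ and $X$ is a locally affinoid diamond over $S$. Let $\kappa(x)$ be the residue field of the valuation ring of a point $x$. On a diamond we use the geometric point, which changes it only by an algebraic extension. For $x\in X$ over $s\in S$, put
\[
e(x)=\operatorname{trdeg}(\kappa(x)/\kappa(s)).
\]
Let $x^\circ$ be the generalization of $x$ of rank one and let $\Gamma_x$ be the value group at $x$. Then
\begin{equation}\label{abh}
e(x)+\dim_{\mathbb{F}_\ell}\Gamma_x/\ell\ \leq\ e(x^\circ)\ \leq\ \trg(X/S).
\end{equation}
The first inequality is Abhyankar's inequality for the valuation which $x$ induces on $\kappa(x^\circ)/\kappa(s^\circ)$. It uses that $\Gamma_s$ and $\Gamma_{x^\circ}=\mathbb{R}_{>0}$ are divisible. We call the t-structure attached to $e$ the \emph{naive} t-structure on $X$.

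For an affinoid perfectoid space $V$, put $\Ob(V)=\cO^+(V)/\cO(V)^{\circ\circ}$. Put $\bar S=\Spec\Ob(S)$. On a scheme of finite presentation over $\bar S$, the relative transcendence degree defines in the same way the relative perverse t-structure of \cite[Theorem 1.1]{HS}. By that theorem, both of its halves are detected on geometric fibres over $\bar S$. Its truncations thus commute with base change and with uniformly bounded filtered colimits.

\section{Nearby cycles}

\subsection{Models}\label{models}

Let $V$ be a chart. It is open in its canonical compactification, where it is cut out by the conditions $|z|\leq1$ for $z\in\cO^+(V)$. Finitely many conditions suffice, by compactness of the constructible topology. Hence there are $z_1,\dots,z_n\in\cO^+(V)$ such that $\Ob(V)$ is integral over $\Ob(S)[z]$. We call these \emph{coordinates}. The map $z:V\to\bD^n_S$ is proper.

A map of locally ringed spaces $\rho:(V,\cO^+/\cO^{\circ\circ})\to Z$ to a scheme gives a morphism of sites $V_{\et}\to Z_{\et}$, since étale maps lift along nilpotent thickenings. If $Z$ is affine, $\rho^{-1}$ takes affine étale $Z$-schemes to affinoids. Coordinates give such a map $\rho_z:V\to\bA^n_{\bar S}$. We call $R\rho_{z*}(\sG|_V)$ the \emph{nearby cycles} of $\sG$ on $V$. Their perverse amplitude does not depend on $z$, because the projection which forgets additional coordinates is finite on the support.

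A \emph{model} of $V$ is a finite set $\Sigma$ of unimodular tuples $(f_0:\dots:f_m)$ in $\cO(V)$, one of which is $(1:z)$ for coordinates $z$. It defines
\[
\rho_\Sigma:V\to\bP_\Sigma:=\bA^n_{\bar S}\times\textstyle\prod\bP^{m}_{\bar S}.
\]
Over each standard affine open of $\bP_\Sigma$, this map is given by coordinates on a rational subset of $V$. Its image $Z_\Sigma$ is closed, by the valuative criterion. With their reduced structures, the $Z_\Sigma$ form a cofiltered system with proper transition maps, which is functorial in $V$ as a pro-scheme. We have
\[
|V|=\varprojlim|Z_\Sigma|,\qquad\kappa(x)=\varinjlim\kappa(\rho_\Sigma x).
\]
Indeed, every rational subset comes from some $Z_\Sigma$. Moreover every element of the valuation ring of $x$ is approximated by a quotient $f/g$, which is seen by the tuple $(g:f:\varpi^N)$.

Let $\cT(V)=\varprojlim Z_{\Sigma,\et}$ be the limit topos. Its points are the geometric points of the fields $\kappa(x)$, so $e$ defines a t-structure on it. There is a morphism $\nu_V:V_{\et}\to\cT(V)$. The neighbourhoods of $\bar x$ in $\cT(V)$ pull back to a system whose limit is the completed strict henselization of $V$ at $x$. Hence
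\begin{equation}\label{inertia}
(R\nu_{V*}\sG)_{\bar x}=R\Gamma(I_x,\sG_{\bar x}),
\end{equation}
where $I_x$ is the inertia group of $x$. Its $\ell$-cohomological dimension is $\dim\Gamma_x/\ell$.

\begin{lem}\label{detect}
The following statements hold, as do their versions with $\leq0$ in place of $\geq0$.
\begin{enumerate}
\item Let $\sG\in D^+(\cT(V))$. If its direct image $\sG_\Sigma$ on every $Z_\Sigma$ is in $\pD^{\geq0}$, then $\sG\in\pD^{\geq0}$.
\item Let $\sG\in D^+(X)$ and fix charts which cover $X$. If the nearby cycles of $\sG$ are in $\pD^{\geq0}$ on every affinoid étale over one of them, then $\sG\in\pD^{\geq0}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use Lemma \ref{criterion}. Let $Z'$ be étale and quasi-compact over some $Z_{\Sigma_0}$, with pullbacks $Z'_\Sigma$. Let $W\subset\varprojlim|Z'_\Sigma|$ be closed, with $e\leq m$ on $W$. Its images $W_\Sigma$ are closed and also satisfy $e\leq m$, and $W$ is the intersection of their preimages. So
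\[
R\Gamma_W(Z',\sG)=R\varprojlim R\Gamma_{W_\Sigma}(Z'_\Sigma,\sG_\Sigma)\in D^{\geq-m}.
\]
For $\leq0$, note that $\sG_{\bar x}$ is the colimit of the stalks of the $\sG_\Sigma$, and that $e(\rho_\Sigma x)=e(x)$ for large $\Sigma$.

(2) Let $q:V\to U$ be one of the charts. By (1), $R\nu_{V'*}\sG$ is in $\pD^{\geq0}$ for every affinoid $V'$ étale over $V$. By Lemma \ref{criterion}, $q^*\sG$ is in $\pD^{\geq0}$. Hence so are $q_*q^*\sG$ and its summand $\sG|_U$. For $\leq0$, the stalk $\sG_{\bar x}$ is the colimit of the stalks of the $R\nu_{V'*}\sG$ over the neighbourhoods $V'$ of $\bar x$.
\end{proof}

The next lemma reduces questions over $S$ to questions over fields.

\begin{lem}\label{fibres}
Let $\Spa(L,L^+)$ be a component of $S$ and let $\mathfrak{o}=L^+/L^{\circ\circ}$. Let $j:\bP_{\Sigma,\tilde L}\to\bP_{\Sigma,\mathfrak{o}}$ be the generic fibre. Then $Rj_*$ is t-exact on bounded complexes. If $\sG$ is bounded and overconvergent, the restriction of $R\rho_{\Sigma*}\sG$ to $\bP_{\Sigma,\mathfrak{o}}$ is $Rj_*R\rho_{\Sigma*}\sG_L$.
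\end{lem}

\begin{proof}
Left t-exactness follows from the right t-exactness of $j^*$. For constructible complexes, t-exactness follows from \cite[Theorems 1.7 and 1.9]{HS}: the functor $Rj_*$ is an equivalence onto the ULA complexes over $\mathfrak{o}$, and these are stable under relative perverse truncation. Right t-exactness in general follows by filtered colimits. The last assertion is \eqref{oc}.
\end{proof}

\subsection{Nearby cycles of formal schemes}

Let $\mathfrak{Y}$ be the formal completion of a product of affine and projective spaces over $L^+$, with $L$ algebraically closed. Write $\psi$ for its specialization morphism of sites and $R\psi$ for the direct image. We need three facts.
\begin{enumerate}
\item[(N1)] $R\psi$ commutes with extension by zero from open formal subschemes \cite[Corollary 3.5.11]{Hub}. Hence it commutes with compactly supported direct image along projections, compatibly with forgetting supports (cf.\ \cite[Lemma 2.34]{GW}).
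\item[(N2)] If $L^+=\cO_L$, then $R\psi\circ D\simeq D\circ R\psi$ (\cite[Theorem 4.4]{GW}, see also \cite[Appendix A]{HZ}).
\item[(N3)] If $L^+=\cO_L$ and $M$ is constructible, then $R\psi M$ is constructible and commutes with algebraically closed extensions of $L$.
\end{enumerate}
For (N3), one may take $M=j_!\Lambda$ for an étale map $j$ from an affinoid. By \cite[Lemma 2.34]{GW}, one reduces to $R\psi\Lambda$ on a model of that affinoid, which can be chosen algebraic \cite[Proposition 1.7.1]{Hub}. One concludes by the comparison theorem \cite[Theorem 3.5.13]{Hub} and \cite[Theorem 1.7]{HS}.

\subsection{Descent to a finite level}\label{level}

The pullback of a ULA complex to a chart is seldom ULA. To use finiteness we descend nearby cycles to a finite level, although the coordinates themselves need not descend.

Let $V=\varprojlim U_i$ be a chart with coordinates $z$, and let $f\in\cO(V)$. Put $Y=\bD^n\times\bP^1$ over $S$, with coordinate $t$ on $\bP^1$. The map $\phi=(z,f):V\to Y$ is proper. Let $\bB$ be the closed $(n+1)$-dimensional polydisc of radius $|\varpi|$ and let $\bar\bB$ be its canonical compactification. Both act on $Y$ by translation. The quasi-compact open subspace
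\[
\{(x,\phi(x)+\beta):\beta\in\bB\}\subset V\times_SY
\]
descends to $W\subset U_i\times_SY$ for all large $i$. Let $j:W\to\bar W=\bar\bB\cdot W$ be the inclusion. We have projections
\[
U_i\xleftarrow{\ u\ }W\xrightarrow{\ v\ }Y,\qquad U_i\xleftarrow{\ \bar u\ }\bar W\xrightarrow{\ \bar v\ }Y.
\]
After pullback to $V$ one sees that $u$ is a $\bB$-torsor, that $\bar u$ is a $\bar\bB$-torsor, and that $\bar u$ and $\bar v$ are proper. By the cohomology of the disc, each of $Ru_*u^*$, $R\bar u_*\bar u^*$ and $Ru_!u^!$ is the identity.

For $c\in\cO(S)^*$ with $|c|\geq1$, let $\psi_c:Y_{\et}\to(\bA^n\times\bP^1)_{\bar S,\et}$ be the specialization for the coordinate $t/c$. The group $\bar\bB$ consists of topologically nilpotent translations, so it acts on every $\psi_c^{-1}(Z')$. Therefore $\psi_c\circ\bar v$ descends to a morphism of sites
\[
\rho_c:U_{i,\et}\to(\bA^n\times\bP^1)_{\bar S,\et},\qquad\rho_c\circ\bar u=\psi_c\circ\bar v.
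\]
Its composite with $V\to U_i$ is the model given by $z$ and $(c:f)$. Omitting $f$ and the factor $\bP^1$, we obtain $\rho:U_{i,\et}\to\bA^n_{\bar S,\et}$ in the same way. The direct images under these maps are the \emph{nearby cycles at level $i$}. Each is a direct summand of the corresponding direct image from $V$, which is their colimit. Lemma \ref{fibres} applies to them as well.

\begin{prop}\label{smoothing}
Let $S=\Spa L$ and $\sF\in\ULA(U_i/S)$. Put $M_*=R\bar v_*\bar u^*\sF$ and $M_!=Rv_!u^!\sF$.
\begin{enumerate}
\item $M_*$ is overconvergent and $M_!$ is constructible. Both vanish where $|t|$ is large.
\item There is a map $\theta:M_*\to M_!$, compatible with extension of $L$, which induces isomorphisms $R\rho_{c*}\sF\simeq R\psi_cM_*\simeq R\psi_cM_!$ for all $c$.
\item $R\rho_{c*}\sF$ is constructible and commutes with algebraically closed extension of $L$. Moreover $R\rho_{c*}D\sF\simeq DR\rho_{c*}\sF$.
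\end{enumerate}
The same holds with $f$ omitted.
\end{prop}

\begin{proof}
Part (1) follows from properties (a) and (b) of \S\ref{ula}, the latter for the base $Y$, and from the boundedness of $f$.

The isomorphism $\sF\simeq Ru_!u^!\sF=R\bar u_*j_!u^!\sF$ is adjoint to a map $\bar u^*\sF\to j_!u^!\sF$, which becomes an isomorphism under $R\bar u_*$. Let $\theta$ be its image under $R\bar v_*$. Since $R\psi_cR\bar v_*=R\rho_{c*}R\bar u_*$, we get (2).

The first assertion of (3) follows from (2) and (N3). By (N2),
\[
DR\psi_cM_!\simeq R\psi_cRv_*u^*D\sF=R\rho_{c*}Ru_*u^*D\sF=R\rho_{c*}D\sF.\qedhere
\]
\end{proof}

\section{Unique continuation}\label{continuation}

The aim of this section is to show that a change of model is exact on the nearby cycles of a ULA complex. The statements we need later are insensitive to a finite extension of $\Lambda$, so we assume here that $\Lambda$ contains the $p$-th roots of unity. We write $\sL(h)$ for the Artin--Schreier sheaf of a function $h$.

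\subsection{An exact functor}

Let $\kappa\subset\kappa'$ be algebraically closed fields of characteristic $p$. Let $\alpha_1,\beta_1,\dots,\alpha_n,\beta_n\in\kappa'$ be algebraically independent over $\kappa$, and put $\sL=\sL(\sum\alpha_kz_k+\beta_kz_k^{p+1})$. For a $\kappa$-variety $Z$ define
\[
T:D^b_c(\bA^n\times Z)\to D^b_c(Z_{\kappa'}),\qquad T(P)=R\mathrm{pr}_!(P_{\kappa'}\otimes\sL).
\]

\begin{lem}\label{fourier}
The map $T(P)\to R\mathrm{pr}_*(P_{\kappa'}\otimes\sL)$ is an isomorphism. The functor $T$ is t-exact and conservative, and it commutes with direct images in the variable $Z$.
\end{lem}

\begin{proof}
The two complexes are the generic fibres of the two relative Fourier transforms of $P\otimes\sL(\sum\beta_kz_k^{p+1})$, and these transforms agree \cite[\S 2]{KL}. Compatibility with direct images follows. So does t-exactness, by Artin vanishing and its dual \cite[\S 4.1]{BBD}.

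For conservativity we treat one variable at a time, so let $n=1$. By base change to a closed point of $Z$, we may assume that $Z$ is a point. By exactness we may assume that $P$ is perverse. If $T(P)=0$, then the Fourier transform of $P\otimes\sL(\beta z^{p+1})$ has finite support. Over $\overline{\kappa(\beta)}$, the sheaf $P$ is then a sum of sheaves $\sL(\gamma z-\beta z^{p+1})[1]$. But $P$ is isomorphic to its conjugate under a $\kappa$-automorphism with $\beta\mapsto\beta+1$, and $\sL(z^{p+1}+\gamma'z)$ is never trivial. Hence $P=0$.
\end{proof}

\subsection{Adjoining one function}

We return to the situation of Proposition \ref{smoothing}. For each real $s\geq1$ choose $c\in L$ with $|c|=s$, and write $\psi_s$ and $\rho_s$ for $\psi_c$ and $\rho_c$. Put $Q_s=R\rho_{s*}\sF$. Let $b:\bA^n\times\bP^1\to\bA^n$ be the projection and let $b^\circ$ be its restriction to $\bA^n\times\bA^1$. The complex $P_s=Rb^\circ_*Q_s$ is the direct image of the restriction of $\sF$ to $\{|f|\leq s\}$, so there are restriction maps $P_s\to P_1$. Let
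\[
K_s=\operatorname{im}\big(\pH^0(Rb^\circ_*\,\pt_{\leq0}Q_s)\to\pH^0(P_s)\big).
\]

\begin{prop}\label{key}
\begin{enumerate}
\item $Rb_*\,\pH^k(Q_1)$ is perverse for every $k$.
\item For all $s>1$ close enough to $1$, the image of $K_s$ in $\pH^0(P_1)$ contains $K_1$.
\end{enumerate}
\end{prop}

We first transfer the problem to the line. Choose a large field $L'\supset L$ whose residue field can serve as $\kappa'$ for $\kappa=\tilde L$. Pull $\sL$ back to $\bD^n_{L'}$. On $\bP^1_{L'}$ we have complexes
\[
E_*=R\mathrm{pr}_*(M_*\otimes\sL)\ \longleftarrow\ E=R\mathrm{pr}_!(M_*\otimes\sL)\ \xrightarrow{\ \theta\ }\ E_!=R\mathrm{pr}_!(M_!\otimes\sL).
\]
The complex $E_*$ is overconvergent. The complex $E_!$ is constructible, since $\mathrm{pr}$ is smooth and quasi-compact \cite[Theorem 6.2.2]{Hub}. By Proposition \ref{smoothing}, (N1) and Lemma \ref{fourier}, the two arrows induce isomorphisms
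\begin{equation}\label{three}
R\psi_sE_*\simeq R\psi_sE\simeq R\psi_sE_!\simeq T(Q_s)\qquad(s\geq1).
\end{equation}

Let $\eta_s\in\bP^1_{L'}$ be the Gauss point of radius $s$. Its inertia group is pro-$p$. By \eqref{inertia}, the generic stalk of $R^k\psi_sE$ is the space of inertia invariants in $\mathcal{H}^k(E)_{\bar\eta_s}$. The same holds for $E_*$ and $E_!$. Thus a class of $E$ defined near $\eta_s$ has zero germ at $\eta_s$ if and only if its image in $E_*$ does, and if and only if its image in $E_!$ does.

Let $\eta_s^+$ and $\eta_s^-$ be the specializations of $\eta_s$ at which $|t|$ is infinitesimally larger and smaller than $s$. A constructible set containing $\eta_s^+$ (resp.\ $\eta_s^-$) contains $\eta_{s'}$ for all $s'$ slightly larger (resp.\ smaller) than $s$.

\begin{lem}\label{uc}
Every class $\xi\in H^k(\{|t|\geq1\},E)$ has zero germ at $\eta_1$.
\end{lem}

\begin{proof}
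Let $J\subset[1,\infty)$ be the set of $s$ for which the germ at $\eta_s$ is nonzero. It is bounded, since $E$ vanishes for large $|t|$. In what follows we omit $\eta_1^-$.

Suppose $s\notin J$. By overconvergence, the image of $\xi$ in $E_*$ has zero germ at $\eta_s^\pm$. It then vanishes near these points, so $J$ is closed.

Suppose $s\in J$. The support of the image of $\xi$ in the constructible sheaf $\mathcal{H}^k(E_!)$ is closed, so it contains $\eta_s^\pm$. It is also constructible, so $J$ is open.

As $[1,\infty)$ is connected and unbounded, $J$ is empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Recall that if $N$ is perverse on a smooth connected curve $C$, then $H^{-1}(C,N)$ injects into the generic stalk of $\mathcal{H}^{-1}(N)$.

(1) The functor $Rb_*$ has perverse amplitude $[-1,1]$. It is enough to show that $\pH^{-1}(Rb_*\,\pH^kQ_1)=0$ for all $k$. The vanishing of $\pH^1$ then follows by applying this to $D\sF$. By Lemma \ref{fourier}, we must show that $H^{-1}(\bP^1,N)=0$ for $N=\pH^k(TQ_1)$.

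On the affine curve $C=\bP^1\smallsetminus\{0\}$, perverse sheaves have cohomology only in degrees $-1$ and $0$. Hence the perverse spectral sequence degenerates, and
\[
H^{k-1}(\{|t|\geq1\},E)=H^{k-1}(C,TQ_1)\longrightarrow H^{-1}(C,N)
\]
is surjective. By Lemma \ref{uc}, every element of the target has zero generic germ. So $H^{-1}(C,N)=0$, and $H^{-1}(\bP^1,N)$ injects into it.

(2) We have $T(P_s)=R\Gamma(\bA^1,TQ_s)=R\Gamma(\{|t|\leq s\},E_*)$, compatibly with restriction in $s$. The subspace $T(K_s)$ is the kernel of the map
\[
H^0(\bA^1,TQ_s)\to H^0(\bA^1,\pt_{>0}TQ_s)=H^{-1}(\bA^1,\pH^1TQ_s).
\]
It therefore consists of the classes in $H^0(\{|t|\leq s\},E_*)$ with zero germ at $\eta_s$.

Let $\xi\in T(K_1)$. As $E_*$ is overconvergent, $\xi$ extends to a larger disc by \eqref{oc}, and the extension has zero germ at $\eta_1^+$. It thus lies in $T(K_s)$ for all $s>1$ close to $1$. The space $T(K_1)$ is finite dimensional, so it is contained in the image of $T(K_s)$ for all such $s$. We conclude because $T$ is exact and conservative.
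\end{proof}

\subsection{Arbitrary models}

\begin{prop}\label{exact}
Let $S$ be a large base, $\sF\in\ULA(X/S)$, and $V$ a chart. Let $\Sigma\subset\Sigma'$ be models of $V$ with the same distinguished coordinates. Then direct image along $\bP_{\Sigma'}\to\bP_\Sigma$ commutes with the perverse truncations of $R\rho_{\Sigma'*}\sF$.
\end{prop}

\begin{proof}
By Lemma \ref{fibres} we may assume that $S=\Spa L$. Call $\Sigma\subset\Sigma'$ \emph{exact} if the conclusion holds. Equivalently, every $\pH^k(R\rho_{\Sigma'*}\sF)$ has perverse direct image. This is local on $\bP_\Sigma$. Further, if $\Sigma'\subset\Sigma''$ is exact, then $\Sigma\subset\Sigma'$ is exact if and only if $\Sigma\subset\Sigma''$ is.

Adjoining a pair $(1:f)$ is exact. Indeed, over a standard affine open of $\bP_\Sigma$ this is Proposition \ref{key}(1), after passing to the colimit over the levels.

It remains to adjoin one tuple $\sigma=(f_0:\dots:f_m)$, and we use induction on $m$, the case $m=0$ being trivial. Let $\Sigma_1$ be obtained from $\Sigma$ by adjoining pairs $(1:f)$. Both $\Sigma\subset\Sigma_1$ and $\Sigma\cup\{\sigma\}\subset\Sigma_1\cup\{\sigma\}$ are exact. So it suffices to treat $\Sigma_1\subset\Sigma_1\cup\{\sigma\}$, and we may do so locally on $\bP_{\Sigma_1}$.

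Scale $\sigma$ so that $\max|f_k|\geq1$ on $V$. After adjoining all the $(1:f_k)$ and localizing, some $f_k$ is a unit. We may thus assume that $f_0=1$. After adjoining $(1:f_1)$ and localizing again, one of $f_1/f_0$ and $f_0/f_1$ is a coordinate. Let $\sigma'$ be obtained from $\sigma$ by dropping its numerator. The map to $\bA^n\times\bP^m$ defined by $\sigma$ is the map to $\bA^n\times\bP^{m-1}$ defined by $\sigma'$, followed by a closed immersion over $\bA^n$. The induction hypothesis applies.
\end{proof}

\section{Perverse truncation}\label{truncation}

Let $S$ be a large base, $X$ a locally affinoid diamond over $S$ and $\sF\in\ULA(X/S)$. Throughout this section,
\[
A=\pt_{\leq0}\sF\longrightarrow\sF\longrightarrow B=\pt_{>0}\sF
\]
is the truncation triangle for the naive t-structure.

\subsection{Truncation commutes with nearby cycles}

\begin{thm}\label{glue}
The complexes $A$ and $B$ are overconvergent. On every chart, the nearby cycles of $A$ are in $\pD^{\leq0}$ and those of $B$ are in $\pD^{>0}$.
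\end{thm}

\begin{proof}
Fix a chart $q:V_0=\varprojlim U_i\to U$. Let $V$ range over the affinoid perfectoid spaces étale over $V_0$. Let $\cT$ be the total topos of the diagram $V\mapsto\cT(V)$. Its objects are the families $(G_V)$ with transitive maps $g^*G_V\to G_{V'}$ for $g:V'\to V$.

The points of the $\cT(V)$ and the function $e$ define a t-structure on $\cT$. Restriction to $\cT(V)$ is right t-exact. Its left adjoint is $G\mapsto(\bigoplus_{g:V'\to V}g^*G)_{V'}$, which is right t-exact because étale maps preserve $e$. Hence restriction is t-exact.

The $\nu_V$ define a morphism $\nu:V_{0,\et}\to\cT$ with $(R\nu_*\sG)_V=R\nu_{V*}(\sG|_V)$. Every neighbourhood of $\bar x$ in $\cT(V)$ is dominated by an affinoid étale neighbourhood of $\bar x$. Therefore, for $G\in D^+(\cT)$,
\begin{equation}\label{stalk}
(\nu^*G)_{\bar x}=\varinjlim_{V\ni\bar x}R\Gamma(\cT(V),G_V)=\varinjlim_{V\ni\bar x}(G_V)_{\bar x}.
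\end{equation}
In particular $\nu^*R\nu_*$ is the identity, so $R\nu_*$ is fully faithful. Let $\cA\to R\nu_*\sF\to\cB$ be the truncation triangle on $\cT$.

\smallskip
\emph{Step 1. The direct images of $\cA_V$ and $\cB_V$ on $Z_\Sigma$ are the truncations of $R\rho_{\Sigma*}\sF$.}
A bounded below complex on $\cT(V)$ is the same as a uniformly bounded below system of complexes on the $Z_\Sigma$, compatible under direct image. By Proposition \ref{exact}, the transition functors preserve the truncation triangles of the $R\rho_{\Sigma*}\sF$. Such triangles are unique up to contractible choice, so they assemble to a triangle on $\cT(V)$. By Lemma \ref{detect}(1), it is the truncation triangle of $R\nu_{V*}\sF$.

\smallskip
\emph{Step 2. Put $\Phi(V)=R\Gamma(\cT(V),\cA_V)$. For $f\in\cO(V)$ put $V_s=\{|f|\leq s\}$. As $s=|\varpi|^{-1/p^k}$ decreases to $1$, we have $\varinjlim\Phi(V_s)\simeq\Phi(V_1)$.}
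Choose coordinates $z$ on $V$. Let $P'_s\to P_s$ be the direct image on $\bA^n_{\bar S}$ of $\cA_{V_s}\to R\nu_{V_s*}\sF$. It suffices to show that $\varinjlim P'_s\to P'_1$ is an isomorphism. By Step 1,
\[
P'_s=Rb^\circ_*\,\pt_{\leq0}Q_s,
\]
in the notation of Proposition \ref{key}, now used on the chart $V$. By Lemma \ref{fibres}, we may check the assertion over the generic point of each component of $\bar S$.

There $Rb^\circ_*$ has perverse amplitude $[-1,0]$. So $\pH^k(P'_s)$ is zero for $k>0$. It maps isomorphically to $\pH^k(P_s)$ for $k<0$, and to $K_s\subset\pH^0(P_s)$ for $k=0$. By \eqref{oc} for $V_1\subset\bigcap V_s$, we have $\varinjlim P_s\simeq P_1$. It remains only to see that $\varinjlim K_s\to K_1$ is surjective. This follows from Proposition \ref{key}(2), on passing to the colimit over the levels.

\smallskip
\emph{Step 3. The complex $\nu^*\cA$ is overconvergent and lies in $\pD^{\leq0}$.}
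The second assertion follows from \eqref{stalk}. For the first, let $\bar x=\Spa(C,C^+)$ be a geometric point. For $h\in\cO_C$ let $\bar x_h\subset\bar x$ be the generalization defined by $|h|\leq1$. Choose a function $f$ on an étale neighbourhood of $\bar x$ with $f-h\in C^{\circ\circ}$. As $V$ runs over the smaller neighbourhoods,
\[
\bar x=\varprojlim_{V,\ s>1}V_s,\qquad\bar x_h=\varprojlim_VV_1.
\]
By Step 2 and \eqref{stalk}, the stalks at $\bar x$ and $\bar x_h$ agree. Since $\Spa C=\varprojlim_h\bar x_h$, they also agree with the stalk at $\Spa C$.

\smallskip
\emph{Step 4. The unit $\cA\to R\nu_*\nu^*\cA$ is an isomorphism.}
By Step 3, the stalk of $\nu^*\cA$ at $\bar x$ lies in $D^{\leq-e(x^\circ)}$. By \eqref{inertia} and \eqref{abh}, $R\nu_*\nu^*\cA$ lies in $\pD^{\leq0}(\cT)$. Its natural map to $R\nu_*\sF$ therefore factors through $\cA$. The composite
\[
\cA\to R\nu_*\nu^*\cA\to\cA
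\]
commutes with the maps to $R\nu_*\sF$, so it is the identity. Thus $\cA$ is a retract of an object in the image of the fully faithful functor $R\nu_*$. The unit is an isomorphism on any such retract.

\smallskip
\emph{Step 5. Conclusion.}
Put $A_0=\nu^*\cA$ and $B_0=\nu^*\cB$. By Steps 1, 3 and 4, they are overconvergent and their nearby cycles on every $V$ lie in $\pD^{\leq0}$ and $\pD^{>0}$. By Lemma \ref{detect}(2), they are the truncations of $q^*\sF$.

Let $q_i:V_0\to U_i$ be the projection. The functor $q_{i*}$ is right t-exact, as one sees on stalks, and left t-exact by adjunction. Since $\sF|_{U_i}$ is a summand of $q_{i*}q^*\sF$, the complexes $A|_{U_i}$ and $B|_{U_i}$ are summands of $q_{i*}A_0$ and $q_{i*}B_0$. Hence they are overconvergent, and their nearby cycles at level $i$ are summands of the nearby cycles of $A_0$ and $B_0$. Now take the colimit over $i$.
\end{proof}

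\subsection{Truncation commutes with base change}

The function $e$ can increase under extension of the ground field. For example, a point of type 4 in the disc acquires a whole disc as its preimage. So compatibility with base change needs an argument. We begin with a statement valid for all complexes.

\begin{lem}\label{disc}
Let $S=\Spa L$ and let $h:X\times\bD^1\to X$ be the projection. Then $h^*[1]$ is t-exact for the naive t-structures.
\end{lem}

\begin{proof}
For $x'$ over $x$ we have $e(x)\leq e(x')\leq e(x)+1$. This gives right t-exactness. Since $h^*[1]=h^![-1]$, it remains to show that $Rh_![1]$ is right t-exact.

Let $\sG$ be a sheaf which vanishes wherever $e>m$. The sheaves $R^kh_!\sG$ vanish wherever $e>m$, and they are zero for $k>2$. We must show that $(R^2h_!\sG)_{\bar x}=0$ if $e(x)=m$. Base change to $\bar x=\Spa(C,C^+)$ and let $i$ be the closed point. The dual of this stalk is
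\[
\Hom(R^2h_!\sG,i_*\Lambda)=\Hom(\sG,h^*i_*\Lambda).
\]
If it is nonzero, then $\sG$ has nonzero stalks on a nonempty open subset of the closed fibre. An open subset of the disc which meets the closed fibre contains a section, by model completeness of algebraically closed valued fields. It then contains a small disc around that section. The Gauss point of this disc in the closed fibre has $e=m+1$, a contradiction.
\end{proof}

\begin{prop}\label{field}
Let $S=\Spa L$, let $L'\supset L$ be a large field and let $g:X_{L'}\to X$ be the projection. Then $g^*A$ and $g^*B$ are the truncations of $g^*\sF$.
\end{prop}

\begin{proof}
Let $A'\to g^*\sF\to B'$ be the truncation triangle. The functor $g^*$ is fully faithful \cite[Theorem 19.5]{ECD}, so $Rg_*g^*\sF=\sF$.

We claim first that $Rg_*A'=A$. Let $P$ be the nearby cycles of $\sF$ on a chart $V$, and let $\bar g:\bA^n_{\tilde L'}\to\bA^n_{\tilde L}$ be the projection. By Proposition \ref{smoothing}(3), the nearby cycles of $g^*\sF$ on $V_{L'}$ are $\bar g^*P$. By Theorem \ref{glue}, the nearby cycles of $Rg_*A'$ on $V$ are then
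\[
R\bar g_*\,\pt_{\leq0}\,\bar g^*P=R\bar g_*\bar g^*\,\pt_{\leq0}P=\pt_{\leq0}P.
\]
Likewise those of $Rg_*B'$ are $\pt_{>0}P$. The claim follows from Lemma \ref{detect}(2).

We claim next that $g^*B\in\pD^{>0}$. Let $V'$ be an affinoid étale over $V_{L'}$. Let $I\subset\Ob(V')$ be a finitely generated ideal with $\dim\Ob(V')/I\leq m$. Write $R\Gamma_I$ for cohomology with supports in the set of points which specialize to the zero locus of $I$. By Lemma \ref{detect}(2), and Lemma \ref{criterion} on affine space, it suffices to show that
\begin{equation}\label{support}
R\Gamma_I(V',g^*B)\in D^{>-m}.
\end{equation}
Write $\Spa L'=\varprojlim Y$, where the $Y$ are rational subsets of polydiscs $\bD^N_L$. To do so, take the rational neighbourhoods of the points defined by finite subsets of $\cO_{L'}$. For small $Y$, the space $V'$ descends to an affinoid $V'_Y$ étale over $V\times Y$, and the generators of $I$ descend to $\Ob(V'_Y)$.

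Choose coordinates $w$ of $V'_Y$ relative to $Y$. They remain relative coordinates as $Y$ shrinks. By Noether normalization, $\Ob(V')/I$ is integral over $\tilde L'[y_1,\dots,y_m]$ for suitable elements $y_k$. These elements and the integral equations of the $w$ descend to some $Y$. From then on, $\Ob(V'_Y)/I$ is integral over $\Ob(Y)[y]$. It has dimension at most $m+N$, where $N=\dim Y$.

Let $h:X\times Y\to X$ be the projection. The complex $h^*\sF$ is ULA over $L$, and $h^*B=\pt_{>N}h^*\sF$ by Lemma \ref{disc}. By Theorem \ref{glue}, the nearby cycles of $h^*B$ on the chart $V'_Y$ are in $\pD^{>N}$. Compute them with coordinates over $L$ which include lifts of the generators of $I$. This gives $R\Gamma_I(V'_Y,h^*B)\in D^{>N-(m+N)}$. The colimit over $Y$ is \eqref{support}.

By the second claim, $A'\to g^*\sF$ factors through $g^*A$. By the first, we obtain maps
\[
A'\to g^*A=g^*Rg_*A'\to A'
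\]
over $g^*\sF$. Their composite must be the identity. So $A'$ is a retract of an object in the image of $g^*$, and the counit $g^*Rg_*A'\to A'$ is an isomorphism.
\end{proof}

\begin{cor}\label{basechange}
For any map $S'\to S$ of large bases, $A_{S'}$ and $B_{S'}$ are the truncations of $\sF_{S'}$.
\end{cor}

\begin{proof}
Let $X_L$ be a generic fibre and $V$ a chart of $X$. Every affinoid étale over $V_L$ comes from an affinoid étale over $V$. By Theorem \ref{glue} and Lemma \ref{detect}(2), $A_L$ and $B_L$ are therefore the truncations of $\sF_L$. By Proposition \ref{field}, the same holds on every generic fibre of $X_{S'}$. So Theorem \ref{glue} gives the required bounds for the nearby cycles of $A_{S'}$ and $B_{S'}$ on those fibres. Both complexes are overconvergent, and Lemma \ref{fibres} extends the bounds to all of $\bar S'$. Apply Lemma \ref{detect}(2) once more.
\end{proof}

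\subsection{Truncation preserves local acyclicity}

We use generic hyperplanes, as in \cite{Bei}, to break $R\pi_!$ into exact functors. Let $K_0=Rj_*\Lambda$ for $j:\mathbb{G}_m\to\bA^1$, and let $K_1=\Lambda_{\{0\}}[-2]$. There is a triangle $K_1\to\Lambda\to K_0$. For $I\in\{0,1\}^n$ and a point $a$ of $\bA^n$, let $K_{I,a}$ be the translate by $a$ of the external product of the $K_{I_k}$. The constant sheaf on $\bA^n$ is an iterated extension of the $K_{I,a}$. Put $|I|=\sum I_k$.

\begin{lem}\label{hyperplane}
Let $\kappa\subset\kappa'$ be algebraically closed fields, and let $a_1,\dots,a_n\in\kappa'$ be algebraically independent over $\kappa$. Then $P\mapsto R\Gamma_c(\bA^n_{\kappa'},P\otimes K_{I,a})[|I|]$ is t-exact on $D^b_c(\bA^n_\kappa)$.
\end{lem}

\begin{proof}
We integrate one variable at a time. Let $P$ be perverse on $\bA^1\times Z$ and let $a$ be transcendental. For $K_1$ the resulting complex is $P|_{a\times Z}[-1]$, which is perverse.

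For $K_0$, let $j_a$ be the inclusion of the complement of $a\times Z$. By generic local acyclicity, $P\otimes K_{0,a}=Rj_{a*}j_a^*P$. This is perverse, so its image under $R\mathrm{pr}_!$ is in $\pD^{\geq0}$. That image is also the direct image, along the affine map $(\bP^1\smallsetminus\{a\})\times Z\to Z$, of the extension of $j_a^*P$ by zero at infinity. Hence it is in $\pD^{\leq0}$.
\end{proof}

\begin{prop}\label{isula}
The complexes $A$ and $B$ are ULA over $S$.
\end{prop}

\begin{proof}
It suffices to verify property (b) of \S\ref{ula} for $A$. Constructibility is v-local, so we need only consider large bases $S'$. By Corollary \ref{basechange} we may take $S'=S$.

We may assume that $X$ is $p$-affinoid. Let $W\to X$ be quasi-compact, separated and étale. Its pullback to the limit of the tower has a finite affinoid cover, with affinoid intersections. This cover descends to a finite level. By the trace splitting and Mayer--Vietoris, we reduce to the case where $W$ is a finite level $U_i$ of a chart, with $\rho:U_{i,\et}\to\bA^n_{\bar S,\et}$ as in \S\ref{level}. Let $\pi$ be its structure map.

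In $\bD^n_S$, with coordinates $a$, intersect the rational subsets $\{|h(a)|\geq1\}$ for all $h\in\cO^+(S)[a]$ having a coefficient equal to $1$. The intersection is affinoid perfectoid. It surjects onto $S$, since it contains the Gauss valuations. Cover it by a large base $S'$. For every $s'\in S'$ over $s\in S$, the residues of the $a_k$ in $\kappa(s')$ are algebraically independent over $\kappa(s)$. It suffices to show that $R\pi_!(A\otimes\rho^*K)$ is constructible on $S'$ for each $K=K_{I,a}$.

For $\sG=A$ or $B$ we have
\begin{equation}\label{pbc}
R\pi_!(\sG\otimes\rho^*K)_{s'}=R\Gamma_c(\bA^n_{\kappa(s')},R\rho_*\sG_{S'}\otimes K).
\end{equation}
To see this, localize $S'$ at $s'$ and replace $\sG$ by $R\bar v_*\bar u^*\sG$ on $\bD^n$, which changes neither side. Then apply (N1), noting that the cohomology sheaves of $K$ are constant along the strata cut out by the hyperplanes $z_k=a_k$.

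On generic fibres, $R\rho_*A$ and $R\rho_*B$ are the truncations of $R\rho_*\sF$. This holds over both $S$ and $S'$, by Theorem \ref{glue} and Corollary \ref{basechange}. By Proposition \ref{smoothing}(3), they are constructible and commute with the field extension. The functor $Rj_*$ of Lemma \ref{fibres} preserves constructibility and commutes with extension of the valuation ring \cite[Theorem 1.7]{HS}. Hence the restriction of $R\rho_*A_{S'}$ to $\bA^n_{\kappa(s')}$ is the pullback of a constructible object of $\pD^{\leq0}(\bA^n_{\kappa(s)})$. The same holds for $B$ and $\pD^{>0}$.

By Lemma \ref{hyperplane} and \eqref{pbc}, the first term of the triangle
\[
R\pi_!(A\otimes\rho^*K)\to R\pi_!(\sF\otimes\rho^*K)\to R\pi_!(B\otimes\rho^*K)
\]
lies in $D^{\leq|I|}(S')$ and the last in $D^{>|I|}(S')$. The middle term is constructible, because $\sF$ is ULA and $\rho^*K$ is a finite extension of shifts of sheaves $j_!\Lambda$, for quasi-compact open immersions $j$. The first term is its ordinary truncation, so it is constructible too.
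\end{proof}

\subsection{The perverse t-structure}

\begin{thm}\label{main}
For every locally affinoid map $X\to S$ of small v-stacks, there is a t-structure on $\ULA(X/S)$ such that the following hold.
\begin{enumerate}
\item If $S$ is a large base and $X$ is a locally affinoid diamond, it is the restriction of the naive t-structure. In this case nearby cycles on all charts are t-exact.
\item Pullback along any $S'\to S$ is t-exact. A complex lies in $\pD^{\leq0}$ or in $\pD^{\geq0}$ if and only if its fibres over all large fields do.
\item Verdier duality exchanges $\pD^{\leq0}$ and $\pD^{\geq0}$.
\item If $h:X'\to X$ is a smooth map of locally affinoid $S$-stacks and $h^!\Lambda$ is locally $\Lambda[2d]$, then $h^*[d]$ is t-exact.
\end{enumerate}
Properties (1), (2) and (4) determine these t-structures.
\end{thm}

\begin{proof}
Suppose first that all bases are large and all stacks are locally affinoid diamonds. Then (1) is Proposition \ref{isula} together with Theorem \ref{glue}. Part (2) follows from Corollary \ref{basechange}, since an overconvergent complex with zero generic fibres is zero. For (3) and (4) we may therefore take $S=\Spa L$. By (1) and Lemma \ref{detect}, each half of the t-structure is detected by nearby cycles at finite levels. So (3) follows from Proposition \ref{smoothing}(3).

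For (4), the invertible complex $h^!\Lambda$ is locally $\Lambda[r]$ for some integer $r$. Let $F$ be a geometric fibre of $h$ over a point of rank one. It is locally affinoid by Lemma \ref{stable}, and $\Lambda$ is ULA on it. We claim that $2e(y)\leq r$ for $y\in F$. Choose a chart around $y$ and coordinates whose image has dimension $m\geq e(y)$. Choose a finite level at which $D\Lambda\simeq\Lambda[r]$, and put $P=R\rho_*\Lambda$. The complex $P$ is supported on the image, and $\mathcal{H}^0(P)$ is nonzero at each of its points. Hence $\mathcal{H}^{-2m}(DP)\neq0$. But $DP\simeq P[r]$ lies in $D^{\geq-r}$, which proves the claim.

By \eqref{abh}, the stalk condition for an overconvergent complex need only be checked at points of rank one. The claim thus shows that $h^*$ sends $\pD^{\leq0}$ to $\pD^{\leq\lfloor r/2\rfloor}$. By (3), it sends $\pD^{\geq0}$ to $\pD^{\geq\lceil r/2\rceil}$. This proves (4). Applied to the constant sheaf on $F$, it also shows that $r$ is even, so that every atlas has an integral relative dimension.

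Now let $X$ be a stack over a large base, with atlas $U$. Then $\ULA(X/S)$ is the limit of the categories $\ULA(U^{\times_Xk}/S)$ along the face maps. Shift each t-structure by the relative dimension over $X$. By (4), the transition functors are t-exact, so the limit carries a t-structure. Taking fibre products of atlases shows that it is independent of $U$ and satisfies (4). Finally, for general $S$, choose a v-hypercover by disjoint unions of large bases over $S_0$, and take the limit again using (2). All the properties can be checked on these covers.
\end{proof}

\begin{rem}\label{closed}
Let $i:X'\to X$ be a closed immersion. A complex $\sF$ on $X'$ is ULA if and only if $i_*\sF$ is \cite[\S IV.2]{FS}. Truncation commutes with restriction to the open complement, so it preserves complexes supported on $X'$. Hence $\ULA(X'/S)$ inherits a self-dual t-structure. By Example \ref{examples}(5) and \cite[Lemma 19.1.5]{SW}, this applies to the Schubert varieties $\mathrm{Gr}_{G,\leq\mu}$ of any reductive group.
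\end{rem}

\section{Artin vanishing}\label{applications}

\begin{cor}\label{artin}
Let $X$ be a locally affinoid diamond over a large field $L$ and let $\sF\in\ULA(X/L)$.
\begin{enumerate}
\item $\sF\in\pD^{\leq0}$ if and only if $R\Gamma(U,\sF)\in D^{\leq0}$ for every $p$-affinoid $U$ étale over $X$.
\item $\sF\in\pD^{\geq0}$ if and only if $R\Gamma_c(U,\sF)\in D^{\geq0}$ for every such $U$.
\end{enumerate}
\end{cor}

\begin{proof}
The complex $R\Gamma(U,\sF)$ is a summand of $R\Gamma(U_i,\sF)=R\Gamma(\bA^n,R\rho_*\sF)$. One implication in (1) therefore follows from Artin vanishing on $\bA^n$. Conversely, $\rho^{-1}$ takes affine étale $\bA^n$-schemes to $p$-affinoids. So the vanishing condition puts the constructible complex $R\rho_*\sF$ in $\pD^{\leq0}$, by \cite[4.1.6]{BBD}. Now apply Lemma \ref{detect}. Part (2) follows from $R\Gamma_c(U,\sF)^\vee=R\Gamma(U,D\sF)$.
\end{proof}

\begin{cor}\label{rigid}
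Let $k$ be a complete algebraically closed non-Archimedean field of residue characteristic $p$.
\begin{enumerate}
\item Let $X$ be an affinoid rigid space or a compactifiable affinoid perfectoid space over $k$, with $\trg X\leq d$. If $\sF$ is a ULA sheaf, then $H^i(X,\sF)=0$ for $i>d$.
\item Let $X$ be a separated adic space of finite type over $k$. Every object of $\ULA(X/k)$ is semi-constructible, and $R\psi_{\mathfrak{X}}:\ULA(X/k)\to D^b_c(\mathfrak{X}_s)$ is t-exact for every formal model $\mathfrak{X}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Cohomology is invariant under extension of $k$, so we may assume that $k^\flat$ is large. Then $X$ is $p$-affinoid, and $\sF[d]\in\pD^{\leq0}$ by \eqref{abh}.

(2) We may assume that $\mathfrak{X}$ is affine, embedded in a formal affine space by functions $z$. The proof of Proposition \ref{smoothing} applies over $k$ with $W=\{(x,y):|y-z(x)|\leq|\varpi|\}\subset X\times\bD^n_k$. It shows that $R\psi_{\mathfrak{X}}\sF$ is constructible and commutes with extension of $k$. So we may assume that $k^\flat$ is large. The residues of the $z$ then lift to coordinates on the limit of a tower over $X$. The complex $R\psi_{\mathfrak{X}}\sF$ is a summand of the nearby cycles on this chart, and Theorem \ref{main}(1) applies.
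\end{proof}

\begin{rem}
In characteristic zero, a Zariski-constructible complex is ULA. Indeed, by \cite[\S 3]{BH} and resolution of singularities, such complexes are locally generated by proper direct images of constant sheaves on smooth spaces. For them, the stalk condition says that $\dim\operatorname{supp}\mathcal{H}^i\leq-i$. By self-duality, our t-structure extends that of \cite[Theorem 4.2]{BH}.
\end{rem}

\begin{cor}\label{affinoid}
Let $f:X\to Y$ be a proper map of locally affinoid diamonds over a large field. Suppose that $Y$ has an étale cover by $p$-affinoids with $p$-affinoid preimages. Then $Rf_*$ is t-exact on ULA complexes.
\end{cor}

\begin{proof}
We may assume that $X$ and $Y$ are $p$-affinoid. By Lemma \ref{stable}, the preimage of every $p$-affinoid is then $p$-affinoid. Both inequalities follow from Corollary \ref{artin}.
\end{proof}

\begin{es}
Let $q$ be the perfectoid cover of the $d$-dimensional affinoid torus over $\mathbb{C}_p$. Its source tilts to a torus, so it is cohomologically smooth. Hence $q_*\Lambda[d]$ is perverse. For $d\geq1$, all of its stalks are infinite dimensional.
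\end{es}

\begin{es}
Let $\mathcal{S}$ be a compact Shimura variety of Hodge type and dimension $d$ over $\mathbb{C}_p$, at infinite level at $p$. Let $K\subset G(\mathbb{Q}_p)$ be a small open pro-$p$ subgroup, so that $\mathcal{S}$ is a $K$-torsor over a smooth rigid space. The Hodge--Tate period map induces a proper map
\[
\pi:\mathcal{S}/K\to[\mathscr{F}\ell/K].
\]
The flag variety is covered by affinoids $O$ with affinoid perfectoid preimages $\mathcal{S}_O$ (\cite[Theorem IV.1.1]{Sch}, \cite[\S 2]{CS}). The atlas of Example \ref{examples}(4) has an étale cover by spaces $(O\times M)/K'$, where $M\subset\mathrm{GL}_n$ is affinoid and $K'\subset K$ is an open subgroup stabilizing $O$ and $M$. Over a large field, these spaces and their preimages $(\mathcal{S}_O\times M)/K'$ are $p$-affinoid. By Corollary \ref{affinoid}, $R\pi_*\Lambda[d]$ is a perverse sheaf on $[\mathscr{F}\ell/K]$. This is the statement which \cite[\S 6.1]{CS} expresses through formal models.
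\end{es}

\end{document}
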